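\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\setlist[enumerate]{itemsep=0pt,parsep=0pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\F{\mathbb F}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}\def\Qp{\mathbb Q_p}\def\Cp{\mathbb C_p}
\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cX{\mathcal X}\def\cZ{\mathcal Z}\def\fA{\mathfrak A}\def\fB{\mathfrak B}
\def\m{\mathfrak m}\def\n{\mathfrak n}\def\bS{\mathbb S}\def\Mb{\overline M}\def\Bh{\widehat B}
\def\rhobar{\overline\rho}\def\LT{\mathrm{LT}_\infty}\def\cExt{\mathcal{E}xt}
\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}\def\End{\operatorname{End}}
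\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}\def\Ind{\operatorname{Ind}}
\def\cInd{\operatorname{c-Ind}}\def\Sym{\operatorname{Sym}}\def\gr{\operatorname{gr}}
\def\Coh{\operatorname{Coh}}\def\Spec{\operatorname{Spec}}\def\Spf{\operatorname{Spf}}
\def\JL{\mathrm{JL}}

\title{A categorical $p$-adic Jacquet--Langlands correspondence over $\Qp$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $D$ be the quaternion division algebra over $\Qp$, where $p\ge5$. For every odd central character, we construct a fully faithful functor from the derived category of smooth $p$-power torsion representations of $D^\times$ of finite length to the derived category of coherent sheaves on the Emerton--Gee stack. Its completions are given by Scholze's functor. No genericity is assumed. For even central characters we obtain full faithfulness on the representations with generic constituents.
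\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p\ge5$, put $G=\GL_2(\Qp)$, and let $D$ be the quaternion division algebra over $\Qp$. Dotto, Emerton and Gee \cite{DEG26} embed the derived category of smooth $p$-power torsion representations of $G$ into ind-coherent sheaves on the Emerton--Gee stack; single blocks were treated in \cite{JNWE}. Emerton, Gee and Hellmann \cite[\S7]{EGH} predict a fully faithful functor of the same kind for $D^\times$, stating the prediction for the trivial central character. The existing results on the $D^\times$-representations $\JL(\rhobar)$ produced by Scholze's functor $\cS^1$ concern one residual Galois representation at a time \cite{Sch18,Lud17,HW24a,HW24b,LW25,Tan26}. In this paper we construct the predicted functor, and prove that it is fully faithful, for every odd central character.

Let $\cO$ be the ring of integers of a large enough finite extension of $\Qp$, with uniformizer $\varpi$ and residue field $\F$. Fix a continuous character $\zeta:\Qp^\times\to\cO^\times$. Let $\cC$ be the category of smooth $\cO[D^\times]$-modules of finite length with central character $\zeta$. Let $\cX$ be the stack of rank $2$ \'etale $(\varphi,\Gamma)$-modules with determinant $\zeta\varepsilon^{-1}$. The residual pseudorepresentations are the closed points $x$ of a chain $X$ of projective lines, and we write $R_x$ for the pseudodeformation ring. If $\zeta$ is odd, the components of $X$ correspond to the irreducible objects $\sigma$ of $\cC$. Let $\cZ_\sigma\subset\cX$ be the reduced substack lying over the component of $\sigma$.

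Theorem~\ref{thm:block} gives a compact $R_x[D^\times]$-module $M_x$ such that $\cS^1(\pi)^\vee\cong\mathbf V(\pi)^\vee\widehat\otimes_{R_x}M_x$ for every $\pi$ in the block of $x$, where $\mathbf V$ is Colmez's functor. Put $M_x(\sigma)=\Hom_{D^\times}(\sigma,M_x^\vee)^\vee$.

\begin{theorem}[Theorem~\ref{thm:final}]\label{thm:main}
Suppose that $\zeta(-1)=-1$. There is an exact $\cO$-linear functor $\fA:\cC\to\Coh(\cX)$ with the following properties.
\begin{enumerate}[label=\alph*)]
\item The induced functor $D^b(\cC)\to D^b_{\rm coh}(\cX)$ is fully faithful.
\item If $\sigma$ is irreducible, then $\fA(\sigma)\cong\cO_{\cZ_\sigma}$.
\item If $A$ is a finite local $\cO$-algebra and $\rho:\Spec A\to\cX$ lies over $x$, then
\[
\rho^*\fA(\sigma)\cong M_x(\sigma)\otimes_{R_x}A,
\]
naturally in $\sigma$ and $\rho$. In particular, the fibre of $\fA(\sigma)$ at $\rhobar$ is dual to $\Hom_{D^\times}(\sigma,\JL(\rhobar))$.
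\end{enumerate}
\end{theorem}

This describes the representation theory of $D^\times$ purely in Galois terms.

\begin{corollary}\label{cor:main}
If $\zeta(-1)=-1$, then $\cC$ is equivalent to the category of coherent sheaves on $\cX$ that are successive extensions of the $(p+1)/2$ sheaves $\cO_{\cZ_\sigma}$.
\end{corollary}

For even $\zeta$ our result is partial, so we do not settle the case of the trivial central character. The stack is then singular over the four Steinberg blocks, and we construct $\fA$ only on their complement. All but six of the irreducible objects of $\cC$ are generic in the sense of Section~\ref{sec:quat}.

\begin{theorem}[Theorem~\ref{thm:final}]\label{thm:even}
If $\zeta(-1)=1$, then Theorem~\ref{thm:main} holds with $\cC$ and $D^b(\cC)$ replaced by their full subcategories generated by the generic irreducible objects.
\end{theorem}

Unlike the category of finite length representations of $G$, the category $\cC$ is a single block, and an irreducible object spreads over a whole projective line. So the theorem cannot be checked on deformation rings. The proof has three steps.

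First we glue the modules $M_x(\sigma)$. We apply Scholze's construction, with coefficients in the tilted structure sheaf, to the universal family of $G$-representations of \cite{DEG26}. The result is a coherent family of $\varphi$-modules, from which we split off the universal $(\varphi,\Gamma)$-module (Section~\ref{sec:construction}).

Next we treat generic $\sigma$ (Section~\ref{sec:generic}). The two neighbours of $\sigma$ give two meromorphic sections of the normal bundle of $\cZ_\sigma$. They are independent by the description of $\gr\JL(\rhobar)^\vee$ due to Hu and Wang, and full faithfulness for $G$ forces both to have poles. This shows that $\fA$ is nonzero on $\Ext^3(\sigma,\sigma)$. Poincar\'e duality and a dimension count finish this case.

Finally we treat the two ends of the chain, where every point is nongeneric (Section~\ref{sec:ends}). We express $\cS^1$ of a principal series through Galois cohomology, which shows that its dual is free of rank $4$ over the Iwasawa algebra of a ramified torus. Combined with the relations and leading coefficients found by Tang \cite{Tan26}, this determines the graded pieces of the family along the end curves.

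\section{Notation and preliminaries}

Write $H=D^\times$ and $K=\GL_2(\ZZ_p)$. After a twist, $\zeta$ is trivial on $Z'=p^\ZZ(1+p\ZZ_p)$; twisting commutes with Scholze's functors \cite[Lemma 7.4]{DPS23}. Put $\overline H=H/Z'$. Smooth representations have central character $\zeta$ unless otherwise stated, and $\vee$ is Pontryagin duality. For a compact module $M$ we write $M(\sigma)=\Hom(\sigma,M^\vee)^\vee$, over $H$ or over $K$. Assertions about a closed point of $X$ can be checked after an unramified extension of $\cO$, and we make such extensions without comment.

\subsection{Quaternionic notation}\label{sec:quat}

We follow \cite[\S2.3]{Tan26}. Let $\varpi_D^2=p$, let $U=(1+\varpi_D\cO_D)/(1+p\ZZ_p)$, and let $\m$ be the maximal ideal of $\Lambda=\F[[U]]$. It is generated by elements $Y,Z$ which are interchanged by $\varpi_D$ and on which $\F_{p^2}^\times$ acts by $\alpha,\alpha^{-1}$, where $\alpha(a)=a^{p-1}$. The $\m$-adic graded ring is the enveloping algebra of the Heisenberg Lie algebra on the symbols $y,z$ and $h=[y,z]$. Let $\gamma\in U$ be the class of $1+\varpi_D$, and put $T=\gamma-1$. Its symbol is $-(y+z)$.

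We label the characters of $\F_{p^2}^\times$ extending $\zeta^{-1}|_{\F_p^\times}$ by \emph{weights}, taken modulo $p+1$, so that $\alpha$ adds $1$ and $\varpi_D$ changes the sign. The weights lie in $\ZZ$ if $\zeta$ is even and in $\frac12+\ZZ$ if $\zeta$ is odd. For $0<j<\frac{p+1}2$, let $\sigma_j$ be the irreducible representation whose dual $Q_j$ has weights $\pm j$. We call $\sigma_j$ \emph{generic} if $\frac32\le j\le\frac{p-2}2$. For odd $\zeta$ the other irreducible representations are the \emph{ends} $\sigma_{1/2}$ and $\sigma_{p/2}$. Shifting the labels by $\frac{p+1}2$ interchanges them, so we only ever discuss $\sigma_{1/2}$. For even $\zeta$ the others are $\sigma_1$, $\sigma_{(p-1)/2}$ and four characters.

Write $\Ext_\F$ for extensions of smooth $\F$-representations of $\overline H$. This group is an orientable Poincar\'e duality group of dimension $3$ at $p$, and $H^1(U,\F)\cong H^2(U,\F)$ is induced from $\alpha$. Hence for irreducible $\sigma,\sigma'$ the pairing
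\begin{equation}\label{eq:PD}
\Ext^i_\F(\sigma',\sigma)\times\Ext_\F^{3-i}(\sigma,\sigma')\longrightarrow\Ext^3_\F(\sigma,\sigma)=\F
\end{equation}
is perfect, and for generic $\sigma_j$
\begin{equation}\label{eq:quiver}
\bigl(\dim\Ext^i_\F(\sigma',\sigma_j)\bigr)_{0\le i\le3}=
\begin{cases}(1,0,0,1),&\sigma'=\sigma_j;\\(0,1,1,0),&\sigma'=\sigma_{j\pm1};\\(0,0,0,0),&\text{otherwise}.\end{cases}
\end{equation}

By \cite[\S3, Lemma 3.1]{Tan26}, there are relations
\begin{equation}\label{eq:rel}
[Y,[Y,Z]]=cZ^p+g(Y,Z),\qquad [Z,[Y,Z]]=-cY^p-g(Z,Y),
\end{equation}
where $c\ne0$ and $g$ is a series of monomials of character $\alpha$ and degree at least $4$, other than $Z^p$. As $p+1$ is even, these monomials have odd degree. So both right-hand sides lie in $\m^5$.

\begin{lemma}\label{lem:none}
Let $\zeta$ be odd. There is no finitely generated $\Lambda$-module $N$ with compatible $\F_{p^2}^\times$-action such that $\gr N\cong\F[z]^2\oplus\F[y]^2$ and the generators of $\F[z]^2$ have weights in $\{-\frac12,-\frac32\}$.
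\end{lemma}

\begin{proof}
By \cite[Lemmas 2.4 and 4.2]{Tan26}, the decomposition lifts uniquely to $N=N_z\oplus N_y$. Then $N_z$ is stable under $\F_{p^2}^\times$ and free over $\F[[Z]]$, and $Y$ raises its $Z$-adic order by at least $2$. Comparing weights, $Y$ raises the order by at least $p-1$. By the first relation in \eqref{eq:rel}, $cZ^p$ then raises it by more than $p$, which is absurd.
\end{proof}

\subsection{The correspondence for \texorpdfstring{$\GL_2(\Qp)$}{GL2(Qp)}}

There is a continuous map $|\cX|\to|X|$, and the completion of $\cX$ along the fibre over a closed point $x$ is the stack of Galois representations with that residual pseudorepresentation \cite{DEG26}. \emph{If $\zeta$ is even, we remove the four Steinberg points from $X$, and their fibres from $\cX$.} A \emph{chart} is a smooth morphism $\Spf B\to\cX$, with $B$ noetherian and with ideal of definition $I\ni\varpi$. We write $\Bh$ for the completion of $B$ at a maximal ideal.

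Normalize Colmez's functor by $\mathbf V(\Ind\chi_1\otimes\chi_2)=\chi_2$, where $\Ind$ is unnormalized parabolic induction. Let $V$ be the dual of the universal Galois representation over $\Bh$. We use the following known facts, with $R=R_x$.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} \cite{Pas13}. The ring $R$ is a power series ring in three variables over $\cO$, and the Cayley--Hamilton algebra $E$ through which $G_{\Qp}$ acts on $V$ is free of rank $4$ over $R$. The functor $\pi^\vee\mapsto\mathbf V(\pi)^\vee$ identifies the duals of locally admissible representations in the block of $x$ with compact $E$-modules. Let $\Pi$ be its inverse and put $P=\Pi(E)$. Then $P^\vee$ is injective among all smooth representations. If $x$ is supersingular, then $E=M_2(R)$. Otherwise the reducibility ideal is generated by a prime element $\delta$, and $E[1/\delta]$ is Azumaya.

\item\label{G2} \cite{JNWE}, \cite[\S3]{DEG26}. Each $\Bh$ over $x$ is regular and flat over $R$. The fibre of the completed stack over the closed point of $R$ is
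\[
B\mu_2,\qquad[\Spec(\F[b,c]/(bc))/\mathbb G_m],\qquad\text{or}\qquad[\mathfrak N/\SL_2],
\]
according as $x$ is supersingular, a sum of distinct characters, or scalar. Here $\mathfrak N\subset\mathfrak{sl}_2^2$ is cut out by the three quadratic invariants. Over a dense open subset of $X$, the stack $\cX_{\rm red}$ is \'etale locally the product of $X$ with the second stack.

\item\label{G3} \cite[\S5]{DEG26}. There is a pro-coherent sheaf $L_\infty$ on $\cX$ with an action of $G$, whose completed pullback to $\Bh$ is naturally $\Pi(V)$. The functor $\mathrm F=L_\infty\otimes^{\mathbf L}_G-$ is fully faithful on complexes with finitely presented cohomology. If $W$ is a $K$-representation of finite length, then $\mathrm F(\cInd W)=L_\infty(W)$ is a coherent sheaf in degree $0$. Here $\cInd$ is compact induction from $K\Qp^\times$.

\item\label{G4} \cite{DEG22,Pas15}. Let $\tau_j$ be the tame lift of $\sigma_j$ to $\cO$, and let $\Theta_j$ be the cuspidal type of its Jacquet--Langlands transfer. The constituents of the reduction of $\Theta_j$ are twists of $\Sym^{2j-2}$ and $\Sym^{p-1-2j}$, where $\Sym^{-1}=0$. They label a component $C_j$ of $X$, and the $C_j$ are the components in their order along the chain. A coordinate on $C_j$ is given by the Hecke operator $T_p$ of one of these Serre weights and $T_p^{-1}$ of the other, or by $T_p+T_p^{-1}$ at an end. For such a weight $W$ and $x\in C_j$, the ring $R$ acts on $P(W)$ through a surjection $R\to\widehat\cO_{C_j,x}$ compatible with this coordinate. Let $I_j$ be its kernel, and put $I_j=R$ if $x\notin C_j$. The nodes of $X$ are supersingular, and at $C_j\cap C_{j+1}$ the ideal $I_j+I_{j+1}$ is maximal \cite[Theorem 6.22]{Sav05}.
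\end{enumerate}

Let $\cZ_j=\cZ_{\sigma_j}$ be the reduced preimage of $C_j$.

\begin{lemma}\label{lem:curve}
The ideal of $\cZ_j$ in $\Bh$ is $I_j\Bh$. There is a flat morphism $f:\cZ_j\to C_j$ inducing $R/I_j\to\Bh/I_j\Bh$, and $Rf_*\cO_{\cZ_j}=\cO_{C_j}$.
\end{lemma}

\begin{proof}
The ring $\Bh/I_j\Bh$ is reduced, because it is flat over $R/I_j$ and its generic fibre has the local equation $bc=0$. Let $\mathcal G$ be the sum of the $L_\infty(W)$ over the weights $W$ of $C_j$. Its completion $\bigoplus_WP(W)\otimes_EV$ is killed by $I_j$ and has full support in $\Spec\Bh/I_j\Bh$. This proves the first assertion, and shows that $\cO_{\cZ_j}$ acts faithfully on $\mathcal G$. By \ref{G4}, a local function on $C_j$ acts on $\mathcal G$ through Hecke operators, and on each completion it acts by an element of $R/I_j$. It therefore lies in $\cO_{\cZ_j}$. This defines $f$.

By \ref{G2}, the cone of $\cO\to Rf_*\cO$ is supported at finitely many points. So it suffices to show that each closed fibre has $R\Gamma(\cO)=\F$. This is clear for the first two stacks in \ref{G2}. For the third, use the Koszul resolution: $\F[\mathfrak{sl}_2^2]$ has a good filtration, hence no higher $\SL_2$-cohomology, and its invariants are polynomials in the three quadrics.
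\end{proof}

For $x\in C_j$ we also write $x$ for the divisor $f^{-1}(x)$. By the lemma, $f^*$ preserves cohomology. In particular $R\Gamma(\cZ_j,\cO(-x))=0$ when $C_j=\PP^1$ and $x$ is rational.

\section{Scholze's functor on a block}

Let $\LT\to\PP^1_{\Cp}$ be the Lubin--Tate $G$-torsor, and let $\cS^i(\pi)=H^i_{\rm \acute et}(\PP^1_{\Cp},\cF_\pi)$. These functors preserve admissibility, vanish on admissible representations for $i>2$, and commute with filtered colimits \cite{Sch18}.

\subsection{Vanishing, and principal series}

The next lemma is due to Ludwig \cite{Lud17} for principal series, and to Hu and Wang \cite{HW24b} for generic supersingular representations.

\begin{lemma}\label{lem:vanish}
Let $\pi$ be an admissible $\F$-representation of $G$ with no nonzero subrepresentation or quotient on which $\SL_2(\Qp)$ acts trivially. Then $\cS^0(\pi)=\cS^2(\pi)=0$.
\end{lemma}

\begin{proof}
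For $\cS^0$ see \cite[Proposition 4.7]{Sch18}. Let $t\in\cO_{\Cp}^\flat$ be a pseudouniformizer. The primitive comparison theorem \cite[Theorem 3.2]{Sch18} and Poincar\'e duality on $\PP^1_{\Cp}$ \cite[\S3.10]{Man22} give compatible almost isomorphisms
\[
\Hom_{\F_p}(\cS^2(\pi),\cO_{\Cp}^\flat/t^m)\cong\Hom(\cF_\pi,\cO^{\flat+}/t^m).
\]
Pulling back to $\LT$ and passing to the limit, we obtain an almost injection
\[
\Hom_{\F_p}(\cS^2(\pi),\cO_{\Cp}^\flat)\longrightarrow\Hom_G(\pi,\cO^{\flat+}(\LT)).
\]
A smooth vector of $\cO^{\flat+}(\LT)$ is a compatible system $(g_n)$ of $p$-power roots of an analytic function on a Lubin--Tate curve of finite level. Such a system is locally constant. Indeed, on a disc a nonzero $g_0$ has no zeros; after normalizing $g_n(0)=1$, we have $|g_n-1|\le r<1$ on a smaller disc, uniformly in $n$, so $g_0=g_n^{p^n}$ equals $1$. Finally, $\SL_2(\Qp)$ acts trivially on the connected components \cite{Str08}. So the target is zero.
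\end{proof}

\begin{proposition}\label{prop:PS}
Let $\chi_1,\chi_2$ be smooth characters of $\Qp^\times$ with values in a finite local $\cO$-algebra $A$, and let $\pi=\Ind\chi_1\otimes\chi_2$. Then inertia acts on $\cS^1(\pi)$ by $\chi_2$. If $A=\F$ and $\chi_1\chi_2$ is odd, then $\cS^1(\pi)^\vee$ is free of rank $4$ over $\F[[T]]$.
\end{proposition}

\begin{proof}
By \cite{Lud17}, $\cS^i(\pi)$ is the cohomology of the quotient of $\LT$ by the Borel subgroup, with coefficients in $\chi_1\otimes\chi_2$. We describe this quotient as in Hansen's appendix to \cite{JL}. Let $\mathbf D=\operatorname{Spa}\overline\F_p((u^{1/p^\infty}))$ be the punctured universal cover of the Honda formal group of height $2$, on which $\varpi_D$ acts by $u\mapsto u^p$. A point of $\LT$ is a pair $(s_1,s_2)$ of points of $\mathbf D_{\Cp}$ with $s_1\wedge s_2\in\Qp(1)\setminus\{0\}$. The map $(s_1,s_2)\mapsto(s_1,s_1\wedge s_2)$ is a torsor under the unipotent radical. Therefore
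\[
\cS^i(\pi)=H^i(\mathbf D_{\Cp}/\Qp^\times,\psi)\otimes\chi_2,\qquad\psi=(\chi_1/\chi_2)^{\pm1},
\]
where $H$ and $G_{\Qp}$ act on the last factor through their action on $\Qp(1)\setminus\{0\}$. With the conventions of \cite{HW24b}, the Galois character is $\chi_2$. The sign in $\psi$ will not matter.

We now use Drinfeld's lemma, as in \cite{Wei17}. The element $p$ acts by the square of the Frobenius of $u$. Absolute Frobenius acts trivially on the \'etale topos, so $\mathbf D_{\Cp}/p^\ZZ$ has the \'etale cohomology of the Fargues--Fontaine curve of the local field $k=\F_{p^2}((u))$. For every finite separable $k'/k$, the structure sheaf of the corresponding curve has cohomology $k'$, in degree $0$ \cite{HP04}. The Artin--Schreier and Hochschild--Serre sequences then show that pullback from $\mathbf D/p^\ZZ$ is an isomorphism
\[
R\Gamma(k,\psi')\xrightarrow{\sim}R\Gamma(\mathbf D_{\Cp}/p^\ZZ,\psi),
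\]
with $\psi'$ unramified. It is equivariant for $\cO_D^\times$ and for inertia, which acts trivially on the source. This proves the first assertion.

Let $L=\Qp(\varpi_D)$. Then $\cO_L^\times=\ZZ_p^\times\times(1+\varpi_D)^{\ZZ_p}$, and $k$ with its $\cO_L^\times$-action is the field of norms of the Lubin--Tate tower of $L$, base changed to $L'=L\mathbb Q_{p^2}$. Hence
\[
H^i(\gamma^{\ZZ_p},\cS^1(\pi))=H^{i+1}(L',\psi'')
\]
for a character $\psi''$ which on inertia is an odd character of $\cO_L^\times$. The cyclotomic character is even on $\cO_L^\times$, so $H^0(L',\psi'')=H^2(L',\psi'')=0$. By the Euler characteristic formula, $H^1(L',\psi'')$ has dimension $[L':\Qp]=4$.
\end{proof}

\subsection{The module \texorpdfstring{$M_x$}{Mx}}

For patched modules, a factorization like a) below appears in \cite{LW25}.

\begin{theorem}\label{thm:block}
Let $x\in X$ be a closed point. There is a compact $R[H]$-module $M_x$, finitely generated over $R[[U]]$, such that:
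\begin{enumerate}[label=\alph*)]
\item $\cS^1(\Pi(N)^\vee)^\vee\cong N\widehat\otimes_RM_x$ as $G_{\Qp}\times H$-modules, naturally in the compact $E$-module $N$;
\item $M_x$ is flat over $R$ and projective over $\cO[[U]]$;
\item $M_x(\sigma_j)$ is finite free over $R/I_j$, and $M_x(\sigma)=0$ if $\sigma$ is a character.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\bS=\cS^1(P^\vee)^\vee$, a right $E$-module. By Lemma~\ref{lem:vanish}, the functor in a) is exact and equals $\bS\widehat\otimes_E-$. So $\bS$ is flat over $R$. It is finitely generated over $R[[U]]$ by admissibility and Nakayama's lemma.

\emph{Step 1: projectivity.} For a Serre weight $W$, the module $\cInd W$ is free over $\F[T_p]$. Since $P^\vee$ is injective, $P$ is projective over $K$ and each $P(W)$ is zero or Cohen--Macaulay of dimension one over $R$. Choose $r$ in the maximal ideal of $R$, regular on all $P(W)$. Then $\pi=(P/(\varpi,r^n))^\vee$ is admissible and injective over $K$, so it is Cohen--Macaulay of dimension $3$. Its derived smooth dual again satisfies the hypothesis of Lemma~\ref{lem:vanish}, since there are no higher extensions between $\pi$ and characters. Scholze's functor commutes with derived smooth duality up to a shift by $2$ and a twist \cite[Theorem 1.2]{HM}. Hence $\cS^1(\pi)$ is Cohen--Macaulay of dimension $3$, that is, $\bS/(\varpi,r^n)$ is projective over $\Lambda$. It follows that $\bS$ is projective over $\cO[[U]]$, and that $r$ is regular on $\bS(\sigma)$ for irreducible $\sigma$.

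\emph{Step 2: the Galois action.} Let $\tau$ be a lattice in an irreducible smooth representation of $\overline H$ in characteristic $0$. By Step 1, $\bS(\tau)$ is $p$-torsion free. Outside the Steinberg blocks, the spectral sequences of \cite[\S3]{CDN23} identify $\bS(\tau)[1/p]$ with the dual of the multiplicity space of $P\otimes\tau$ in the first \'etale cohomology of the Drinfeld tower. This space is computed in \cite[Theorem 0.1 and \S5]{CDN23}, with the following outcome. It is zero if $\tau$ is a character. Otherwise $R$ acts through the reduced quotient of $R[1/p]$ parametrizing the potentially Barsotti--Tate representations with the parameter of $\tau$, and $G_{\Qp}$ acts through $E$. As $\bS$ embeds in a product of modules $\bS(\tau)[1/p]$, it is an $E$-bimodule.

\emph{Step 3: factorization.} Let $M_x\subset\bS$ be the centralizer of $E$. We claim that $E\otimes_RM_x\to\bS$ is bijective. A flat $R$-module is the intersection of its localizations at the primes of height one, and so is the kernel of a map of flat modules. We may thus localize at such a prime. The claim is clear where $E$ is Azumaya.

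At $(\delta)$, after an unramified extension, $E$ has a basis $e_1,e_2,b,c$ with orthogonal idempotents $e_i$ and
\[
b\in e_1Ee_2,\qquad c\in e_2Ee_1,\qquad bc=\delta e_1,\qquad cb=\delta e_2.
\]
Its simple modules $Ee_1/Ec$ and $Ee_2/Eb$ are the two characters at the generic point of the reducible locus, and they differ on inertia. By Proposition~\ref{prop:PS}, applied to the universal deformation of $\chi_2$, inertia acts on $\bS e_1/\bS c$ through the first character. So $e_2$ kills this module. Writing $\bS_{ik}=e_i\bS e_k$, we get $\bS_{21}=\bS_{22}c$, and likewise $\bS_{12}=\bS_{11}b$. For $m\in\bS_{11}$, define $m'\in\bS_{22}$ by $cm=m'c$. Then $bm'c=\delta m=mbc$, so $bm'=mb$, and $m+m'$ is central. By symmetry $m\mapsto m'$ is bijective. The claim follows, and with it a). Since $M_x$ is a direct summand of $\bS$, we also get b).

\emph{Step 4: supports.} By Step 2, $M_x(\tau_j)\otimes_R\Bh$ is a module over the potentially Barsotti--Tate quotient of $\Bh$ of type $\Theta_j$. The special fibre of this quotient is generically reduced with support $\cZ_j$, by the geometric Breuil--M\'ezard theorem \cite[\S8.6]{EG23}. So $M_x(\sigma_j)$ is supported on $\Spec R/I_j$ and is generically killed by $I_j$. It has positive depth by Step 1, so it is free over the discrete valuation ring $R/I_j$. A character lifts to characteristic $0$, so the last assertion follows from Step 2.
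\end{proof}

\subsection{The fibres}

Put $\Mb_x=M_x\otimes_R\F$. By Theorem~\ref{thm:block}, $\Mb_x^\vee$ is the representation $\JL(\rhobar)$ attached to $x$, and
\begin{equation}\label{eq:ext-fibre}
\Ext^i_\F(\sigma,\Mb_x^\vee)\cong\Ext^i_{R/\varpi}(M_x(\sigma),\F)
\end{equation}
for $\sigma$ killed by $\varpi$. In the generic case we quote the following result. Part a) is due to Hu and Wang \cite{HW24a,HW24b}; see \cite[Proposition 7.1]{Tan26}. Part b) is the case $r=1$ of \cite[\S5.1 and Proposition 5.2]{Tan26}.

\begin{proposition}\label{prop:known}
\begin{enumerate}[label=\alph*)]
\item If $\sigma_j$ is generic and $x\in C_j$ is not a node, then $\gr\Mb_x\cong Q_j\otimes\F[y,z]/(yz)$. At a node which is not on an end curve, the cosocle of $\Mb_x$ is multiplicity free.
\item If $x\in C_{3/2}$ is not a node, then $\m\Mb_x=N_z\oplus\varpi_DN_z$ as a $\Lambda$-module. Here $N_z$ is free over $\F[[Z]]$ on elements $a,e$ of weights $-\frac52,\frac12$, and for some $b\in\F^\times$ and all $k\ge0$,
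\[
YZ^ka\equiv b(k+2)Z^{k+2}e\pmod{Z^{k+p}N_z},\qquad YZ^ke\in Z^{k+2}N_z.
\]
\end{enumerate}
\end{proposition}

The fibres over an end curve have a different shape.

\begin{proposition}\label{prop:end-fibre}
Let $x\in C_{1/2}$ be different from the node. Then $\gr^0\Mb_x\cong Q_{1/2}$, $\gr^1\Mb_x\cong Q_{3/2}$, and $\dim\gr^n\Mb_x=4$ for $n\ge2$.
\end{proposition}

\begin{proof}
Write $M=\Mb_x$. By Proposition~\ref{prop:PS}, $M$ is free of rank $4$ over $\F[[T]]$. Hence $\dim\gr^nM\le4$ for all $n$, and if $\gr M$ is finite over $\F[w]$, where $w=y+z$, then it has rank $4$. By \eqref{eq:ext-fibre}, the minimal generators and relations of $M$ have weights $\pm\frac12$. Let $e_1,\dots,e_d$ be the generators of weight $-\frac12$, so that $d\in\{1,2\}$, and put $e_i'=\varpi_De_i$. For reasons of weight, the $ze_i,ye_i'$ are independent in $\gr^1M$, and the $z^2e_i,y^2e_i'$ are independent in $\gr^2M$.

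If $d=2$, these are bases. Then $y$ and $h$ kill the $e_i$, and comparing ranks gives $\gr M=\F[z]^2\oplus\F[y]^2$. This contradicts Lemma~\ref{lem:none}. So $d=1$, and we drop the index.

If $ye\ne0$, there are no relations of degree one. Then $z^2e,y^2e,z^2e',y^2e'$ are independent, so $yze=zye=0$. Comparing ranks gives $\gr M=Q_{1/2}\otimes\F[y,z]/(yz)$, and $\m M$ contradicts Lemma~\ref{lem:none}. So $ye=ze'=0$.

Let $\widetilde M$ be the module presented by the two relations with these leading terms. Then $\gr\widetilde M$ has the basis $z^ih^ke,\ y^ih^ke'$. In degrees $1,2,3$, the only basis vectors of weight $\pm\frac12$ are $he$ and $he'$. They survive in $\gr M$, since otherwise its rank would be at most $2$. So the kernel of $\widetilde M\to M$ lies in $\m^4\widetilde M$, and $\gr^2M$ and $\gr^3M$ have dimension $4$. It follows that $\m^3M=T\m^2M$ and $\m^4M=T^2\m^2M$. Thus $y,z$ map $\gr^2M$ into $w\gr^2M$, and $h$ maps it into $w^2\gr^2M$. As $[y,w]=-[z,w]=h$ is central, $\F[w]\gr^2M$ is a submodule. It therefore equals $\gr^{\ge2}M$, and having rank $4$ it is free over $\F[w]$.
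\end{proof}

\section{Construction of the functor}\label{sec:construction}

Let $F_\infty$ be the completion of $\Qp(\mu_{p^\infty})$, with Galois group $\Gamma$ and tilted ring of integers $\cO^\flat=\F_p[[t^{1/p^\infty}]]$. We also write $t$ for its Teichm\"uller lift. For an $\cO/\varpi^n$-algebra $A$ of finite type, put
\[
\widetilde A=(A\otimes_{\ZZ_p}W(\cO^\flat))^\wedge_t[1/t].
\]
This is a noetherian ring. It contains $A((t))$ as a direct summand, and $\varphi(t)=t^p$.

\subsection{A lemma on \texorpdfstring{$\varphi$}{phi}-modules}

\begin{lemma}\label{lem:phi}
Let $\cP$ be a finitely generated $\widetilde A$-module with a bijective semilinear $\varphi$. Then $\cP^{\varphi=1}$ is finitely generated over $A$, and for each maximal ideal $\n\subset A$ its completion is $\varprojlim_k(\cP/\n^k\cP)^{\varphi=1}$.
\end{lemma}

\begin{proof}
Two surjections $\widetilde A^r\to\cP$ differ by an automorphism after adding $r$ zero generators to each. So $\cP$ is a quotient of a free \'etale $\varphi$-module, and hence the cokernel of a map between two such. Base change from $A((t))$ to $\widetilde A$ is an equivalence on projective \'etale $\varphi$-modules \cite[\S2.6]{EG23}. Thus $\cP=\cP_0\otimes\widetilde A$ for a finitely generated \'etale $\varphi$-module $\cP_0$ over $A((t))$. If $\cP_0$ is projective, the equivalence, applied to $\Hom$ and $\Ext^1$, shows that $\varphi-1$ is bijective on $\cP/\cP_0$. This passes to cokernels. We may therefore replace $\cP$ by $\cP_0$.

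Choose a finitely generated $A[[t]]$-submodule $\mathfrak M$ spanning $\cP_0$, and $s\ge1$ with $t^s\mathfrak M\subset\varphi^*\mathfrak M\subset t^{-s}\mathfrak M$. Then $\varphi-1$ is bijective on $t^s\mathfrak M$. If $v=\varphi(v)$ lies in $t^{-a}\mathfrak M$, then it lies in $t^{-\lceil(a+s)/p\rceil}\mathfrak M$, by faithful flatness of $\varphi$. So every invariant lies in $t^{-s}\mathfrak M$, and
\[
\cP_0^{\varphi=1}=\ker\bigl(\varphi-1:t^{-s}\mathfrak M/t^s\mathfrak M\to\cP_0/t^s\mathfrak M\bigr).
\]
This module is finitely generated, and its completion is $\widehat\cP^{\varphi=1}$, where $\widehat\cP=\cP_0\otimes\widehat A_\n((t))$.

The same $s$ works modulo $\n^k$. By compactness, a compatible system of invariants lifts to $v\in\widehat\cP$ with $(\varphi-1)v\in\mathcal Q:=\bigcap_k\n^k\widehat\cP$. It remains to show that $\mathcal Q=0$. Since $\n\mathcal Q=\mathcal Q$, the annihilator $\mathfrak a$ of $\mathcal Q$ contains some $t^a-g$ with $g\in\n\widehat A_\n[[t]]$. Since $\mathcal Q$ is an \'etale $\varphi$-module, $\varphi^r(\mathfrak a)$ generates $\mathfrak a$. So if we write $t^a-g=\sum_{0\le i<p^r}t^i\varphi^r(g_i)$, then all $g_i$ lie in $\mathfrak a$. For $p^r>a$, the element $g_a$ is a unit.
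\end{proof}

\subsection{Scholze's functor in families}

The $G/Z'$-torsor $\LT/Z'$, with its action of $\overline H$, descends to a form $\mathbf P$ of $\PP^1$ over $\Qp$ \cite[Theorem 3.49]{RZ96}. Fix a chart $B$, and let $L_B$ be the completed pullback of $L_\infty$. For an injective $I$-power torsion $B$-module $J$, put $\pi(J)=\Hom_B^{\rm cont}(L_B,J)$. This is a smooth $\varpi$-divisible representation of $G$. Let $N$ be a finitely generated $I$-power torsion $B$-module, with a finite resolution $J^\bullet$ by such injectives. For $\sigma\in\cC$, define
\[
\cK_m(\sigma,N)=R\Gamma\Bigl(\overline H,R\Gamma_{\rm \acute et}\bigl(\mathbf P_{F_\infty},\cF_{\Hom_\cO(\sigma,\pi(J^\bullet))}\otimes_{\ZZ_p}W(\cO^{\flat+})/t^m\bigr)\Bigr)
\]
and $\cK(\sigma,N)=(R\varprojlim_m\cK_m(\sigma,N))[1/t]$. This is a $B$-linear triangulated functor of $N$. It carries commuting actions of $\Gamma$ and of a bijective $\varphi$.

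\begin{proposition}\label{prop:finite}
If $N$ is a module over $A=B/I^n$, then each $H^i\cK(\sigma,N)$ is finitely generated over $\widetilde A$.
\end{proposition}

\begin{proof}
Call a $B\otimes W(\cO^\flat)$-module \emph{small} if it is killed by a power of $(I,t)$ and is almost finitely generated. Algebras of finite type over $\cO^\flat/t$ are almost noetherian \cite[\S2.11]{Zav}, so small modules form a Serre subcategory. We first show that $H^i\cK_1$ is small, by the method of \cite[\S3]{Sch18}. By almost purity we may replace $F_\infty$ by $\Cp$. By Hochschild--Serre we may replace $\overline H$ by an arbitrarily small open normal subgroup $H'$, and omit $\sigma$.

Let $K'\subset G/Z'$ be open and uniform. By \ref{G3} and Nakayama's lemma, $L_B$ has a resolution $F_\bullet$ by finite free $B[[K']]$-modules. The filtration of $B[[K']]$ defined by $I$ and the augmentation ideal is complete with noetherian graded ring, so it has the Artin--Rees property \cite[Chapter II]{LvO96}. Hence $\Hom^{\rm cont}_B(-,J)$ is exact on finitely generated $B[[K']]$-modules. It follows that $\pi(J^\bullet)|_{K'}$ is quasi-isomorphic to $\Hom_B^{\rm cont}(F_\bullet,N)$, whose terms are finite sums of copies of $C(K',N)$.

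Let $\cU'\Subset\cU$ be affinoids in $\PP^1_{\Cp}$ which lift to level $K'$, and take $H'$ small enough to stabilize the lifts. On $\cU/H'$ the sheaf $\cF_\pi$ depends only on $\pi|_{K'}$. If $\pi=C(K',N)$ and $pN=0$, then
\[
H^i(\cU/H',\cF_\pi\otimes\cO^{\flat+}/t)=N\otimes_{\F_p}H^i(\widetilde\cU/H',\cO^{\flat+}/t),
\]
where $\widetilde\cU\subset\LT/Z'$ is the preimage of the lift. The spaces $\widetilde\cU'/H'\Subset\widetilde\cU/H'$ are quasicompact open subsets of a Drinfeld covering. As shown in \cite[\S3]{Sch18}, the restriction map between their cohomology groups has almost finitely generated image. So for $\pi=C(K',N)$, restriction from $\cU/H'$ to $\cU'/H'$ has small image.

Now use \cite[Lemma 5.4]{Sch13}, whose proof works for any Serre subcategory: a long enough composite of maps of first quadrant spectral sequences, each with small images on the first page, has small image on a given term of the abutment. Apply it first along a chain of nested affinoids, to the filtration of $N$ by powers of $p$ and to the resolution above. This shows that restriction has small image for $\pi(J^\bullet)$. Then apply it to the \v Cech spectral sequences of a chain of nested finite covers of $\PP^1_{\Cp}$. This shows that the identity of $H^i\cK_1$ has small image.

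Let $\cP^+=H^i(R\varprojlim\cK_m)$. It is killed by $I^n$ and derived $t$-complete, and $\cP^+/t\subset H^i\cK_1$ is small. Choose a finitely generated submodule whose quotient $\mathcal Q$ satisfies $t^{1/p}\mathcal Q\subset t\mathcal Q$. Then $t^{1/p}\mathcal Q$ is derived complete and $t$-divisible, hence zero. So $\cP^+[1/t]$ is finitely generated.
\end{proof}

\subsection{The functor}

\begin{theorem}\label{thm:construction}
There is an exact $\cO$-linear functor $\fA:\cC\to\Coh(\cX)$ with isomorphisms
\[
\fA(\sigma)\otimes\Bh\cong M_x(\sigma)\otimes_R\Bh,
\]
natural in $\sigma$ and compatible with morphisms of charts. It can be chosen so that $\fA(\sigma_j)\cong\cO_{\cZ_j}$ for all $j$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:block}, $M_x(\sigma)$ is zero or Cohen--Macaulay of codimension $3$ over $R$. Put $M_x(\sigma)^\dagger=\Ext^3_R(M_x(\sigma),R)$. Let $B$ be a chart and put $A=B/I^n$, where $n$ is at least the length of $\sigma$. Then $I^n$ kills every $M_x(\sigma)^\dagger\otimes_R\Bh$. Let $\widetilde D$ be the base change to $\widetilde A$ of the dual of the universal $(\varphi,\Gamma)$-module, and define
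\[
\fB(\sigma)(B)=\bigl(\widetilde D\otimes_{\widetilde A}H^4\cK(\sigma,A)\bigr)^{\varphi=1,\Gamma}.
\]
By Proposition~\ref{prop:finite} and Lemma~\ref{lem:phi}, this is a finitely generated $A$-module. We compute its completion at a maximal ideal $\n$ over $x$.

Let $N=A/\n^k$, and take $J^\bullet$ to be $\n$-power torsion. By \ref{G3}, $\pi(J)^\vee=\Pi(V\otimes J^\vee)$. Lemma~\ref{lem:vanish} and Theorem~\ref{thm:block} give
\[
R\Hom_H\bigl(\sigma,R\Gamma(\PP^1_{\Cp},\cF_{\pi(J^\bullet)})\bigr)\cong V^*\otimes_{\Bh}R\Hom_R(M_x(\sigma),N)[-1].
\]
The cohomology groups are finite, and the fourth is $V^*\otimes M_x(\sigma)^\dagger\otimes_RN$. By primitive comparison and almost purity, $H^4\cK(\sigma,N)$ is the perfect $(\varphi,\Gamma)$-module of this Galois representation.

The functor $\cK(\sigma,-)$ commutes with tensoring by the Koszul complexes on powers of generators of $\n$. Their higher homology on finitely generated modules over the noetherian rings $A$ and $\widetilde A$ is pro-zero. So the systems $H^4\cK(\sigma,A)/\n^k$ and $H^4\cK(\sigma,A/\n^k)$ are pro-isomorphic. Invariants of a group on a finitely generated $A$-module commute with completion, so Lemma~\ref{lem:phi} gives
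\[
\fB(\sigma)(B)\otimes\Bh\cong\bigl(\End(V)\otimes_RM_x(\sigma)^\dagger\bigr)^{G_{\Qp}}.
\]
The module $M_x(\sigma)^\dagger\otimes_R\Bh$ is a successive extension of the reduced rings $\Bh/I_j\Bh$. At their generic points, $V$ is absolutely irreducible or a nonsplit extension of distinct characters. So the trace zero part of $\End(V)$ contributes no invariants, and the completion is $M_x(\sigma)^\dagger\otimes_R\Bh$.

These identifications are natural in $\sigma$, $n$ and $B$. Hence $\fB(\sigma)(B)$ is independent of $n$, and the base change maps for smooth morphisms of charts are isomorphisms. We obtain a coherent sheaf $\fB(\sigma)$. Put $\fA(\sigma)=\cExt^3(\fB(\sigma),\cO_\cX)$. By biduality it has the required completions, and so $\fA$ is exact.

By Theorem~\ref{thm:block} c), $\fA(\sigma_j)$ is a vector bundle on the connected stack $\cZ_j$. It has rank one by Propositions~\ref{prop:known} a) and~\ref{prop:end-fibre}. Stabilizers act trivially on its fibres, so by \ref{G2} it has a generating section over a dense open subset of $C_j$. Near any other point $x$, clear the poles of this section. In the versal ring at the closed point over $x$ it becomes an invariant function, that is, an element of $\widehat\cO_{C_j,x}$. So its divisor is a sum of fibres, and $\fA(\sigma_j)$ is pulled back from $C_j$.

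Finally, let $x\in C_j(\F)$ be a smooth point of $X$, and let $u\in R_x$ lift a uniformizer of $R_x/I_j$. On each $B/I^n$, the equation $u=0$ defines a finite thickening of the fibre over $x$. These thickenings form a Cartier divisor on $\cX$, which meets $\cZ_j$ in $x$ and misses the other $\cZ_i$. Its line bundle is trivialized on the completion along every fibre. Twisting $\fA$ by such line bundles, we may arrange that $\fA(\sigma_j)\cong\cO_{\cZ_j}$ for all $j$.
\end{proof}

\section{The generic components}\label{sec:generic}

\subsection{A criterion}

Let $\sigma^{(n)}$ be the $\zeta$-part of $\F[[\overline H]]/\m^n$. For a coherent sheaf $\cF$ on $\cX_\F$, put
\[
\Phi^i(\cF)=\varinjlim_n\Ext^i_{\cX_\F}(\fA(\sigma^{(n)}),\cF).
\]
This is a smooth representation of $H$, through right multiplication on $\sigma^{(n)}$.

\begin{lemma}\label{lem:criterion}
For an irreducible $\sigma$, the following are equivalent:
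\begin{enumerate}[label=\alph*)]
\item $\Ext^i_\F(\sigma',\sigma)\to\Ext^i_{\cX_\F}(\fA\sigma',\fA\sigma)$ is bijective for all $i$ and all irreducible $\sigma'$;
\item $\sigma\to\Phi^0(\fA\sigma)$ is bijective, and $\Phi^i(\fA\sigma)=0$ for $i>0$.
\end{enumerate}
They imply that $\Ext^i_\cC(\sigma',\sigma)\to\Ext^i_\cX(\fA\sigma',\fA\sigma)$ is bijective for all $i$ and all $\sigma'\in\cC$.
\end{lemma}

\begin{proof}
D\'evissage shows that a) implies b). Conversely, b) says that the $\delta$-functor $\Ext^i_{\cX_\F}(\fA(-),\fA\sigma)$ is effaceable and equals $\Hom(-,\sigma)$ in degree $0$, which gives a).

Over $\cO$, test effaceability on the $\zeta$-parts $\tau_{k,H'}$ of $(\cO/\varpi^k)[\overline H/H']$, for $H'$ open and normal. We have
\[
R\Hom_\cX(\fA\tau_{k,H'},\fA\sigma)=R\Hom_{\cX_\F}(\fA\tau_{k,H'}\otimes^{\mathbf L}_\cO\F,\fA\sigma).
\]
The derived tensor product has $H^0=\fA\tau_{1,H'}$, and its $H^{-1}$ has zero transition maps in $k$. So the colimit of these groups is again $\Phi^\bullet(\fA\sigma)$.
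\end{proof}

\subsection{The normal bundle}

In the rest of this section $\sigma=\sigma_j$ is generic. Put $\sigma_\pm=\sigma_{j\pm1}$, $x_\pm=C_j\cap C_{j\pm1}$, $\cZ=\cZ_j$ and $\cL=\fA\sigma$. The embedding $\cZ\subset\cX_\F$ is regular of codimension $2$. If $\cN$ is its normal bundle, then $\cExt^\bullet_{\cX_\F}(\cL,\cL)=\bigwedge^\bullet\cN$.

Let $e$ be a generator of weight $j$ of the projective envelope of $Q_j$. Let $E_+^\vee$ be the quotient of this envelope with basis $e,Ye,ZYe$ and their translates by $\varpi_D$. Define $E_-^\vee$ in the same way using $e,Ze,YZe$. Then $E_\pm$ is uniserial, with constituents $\sigma,\sigma_\pm,\sigma$. Away from $\cZ_{j\pm1}$, the sheaf $\fA(E_\pm)$ is an extension of $\cL$ by itself. It therefore defines a section $n_\pm$ of $\cN$ over $\cZ\setminus x_\pm$.

\begin{proposition}\label{prop:normal}
The sections $n_+,n_-$ induce an isomorphism $\cO(-x_+)\oplus\cO(-x_-)\cong\cN$.
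\end{proposition}

\begin{proof}
At $x_+$, choose $u\in I_{j+1}$ lifting a uniformizer of $R/I_j$. It kills $M_{x_+}(\sigma_+)$, so multiplication by $u$ on $M_{x_+}(\sigma)$ lifts to a map into $M_{x_+}(E_+/\sigma)$. Hence $un_+$ is regular at $x_+$. The same holds for $n_-$, so the map is defined.

Let $x\ne x_\pm$, and suppose that $\lambda n_++\mu n_-$ vanishes at $x$, with $(\lambda,\mu)\ne0$. This section is the class of $\fA(E_0)$, where $E_0^\vee$ has basis $e,Ye,Ze,v$ and their translates, with $ZYe=\lambda v$ and $YZe=\mu v$. Its vanishing means that $M_x(E_0)$ is not cyclic, that is, $\Hom_H(\Mb_x,E_0^\vee)$ has dimension $2$. Then $\Mb_x$ surjects onto $E_0^\vee$, which contradicts Proposition~\ref{prop:known} a). So the map is an isomorphism away from the nodes. Consequently $\bigwedge^2\cN\cong f^*\cO(d-2)$, where $d\ge0$ is the total order of vanishing of its determinant. Moreover $\cN$ has no cohomology above degree $1$.

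To show that $d=0$ we use $G$. Let $W_1,W_2$ be the Serre weights of $C_j$, and let $W$ be a reduction of $\Theta_j$ which is a nonsplit extension of $W_1$ by $W_2$. We claim that $L_\infty(W)$ is a line bundle on $\cZ$. By \ref{G3} and \ref{G4}, it is an extension of line bundles on the two components of $\cZ$, so it suffices to check that it is cyclic at the split points. Its fibre there is dual to $\Hom_K(W,\pi_1\oplus\pi_2)$, where $\pi_i$ is the principal series with $K$-socle $W_i$. The invariants of $\pi_2$ under the first congruence subgroup do not contain $W_1$ as a constituent. So this space has dimension one, which proves the claim.

The normal bundle of $\cZ$ in $\cX$ is an extension of $\cO$ by $\cN$. Full faithfulness in \ref{G3} now gives
\[
H^1(\cZ,\textstyle\bigwedge^2\cN)=\Ext^4_\cX(L_\infty(W),L_\infty(W))=\Ext^4_G(\cInd W,\cInd W),
\]
with extensions taken over $\cO$. By Frobenius reciprocity, the right side contains
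\[
\Ext^4_K(W,W)=H^3(\operatorname{PGL}_2(\ZZ_p),\End_\F W).
\]
This is nonzero by Poincar\'e duality. Therefore $d=0$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:generic}
A generic $\sigma$ satisfies the conditions of Lemma~\ref{lem:criterion}.
\end{theorem}

\begin{proof}
We first show that $\fA$ is nonzero on $\Ext^3_\F(\sigma,\sigma)$. Let $E'=E_+/\sigma$, with projection $q:E'\to\sigma$. Let $E''$ be the radical of $E_-$, with inclusion $\iota:\sigma\to E''$. The classes of $E_+$ and $E_-$ compose to a morphism
\[
\theta:E'\longrightarrow\sigma[1]\longrightarrow E''[2].
\]
Since $\Ext^2_\F(\sigma_+,\sigma_-)=0$, the restriction of $\theta$ to $\sigma_+\subset E'$ lifts to $\theta':\sigma_+\to\sigma[2]$. Let $\xi\in\Ext^3_\F(\sigma,\sigma)$ be the product of $\theta'$ with the class of $E'$.

Suppose that $\fA(\xi)=0$. Then $\fA(\theta')$ extends to $\psi:\fA(E')\to\cL[2]$. Away from $\cZ_{j+1}$ the map $q$ is invertible, and $\psi q^{-1}$ gives a section of $\bigwedge^2\cN$ over $\cZ\setminus x_+$. Away from $\cZ_{j-1}$ the map $\iota$ is invertible, and $\iota^{-1}\theta-\psi$ vanishes on $\fA(\sigma_+)$. It therefore factors through $q$, and gives a section over $\cZ\setminus x_-$. The sum of the two sections is the image of $\iota^{-1}\theta q^{-1}$, which is $\pm n_+\wedge n_-$. Let $s$ be a coordinate on $C_j$ with divisor $x_--x_+$. By Proposition~\ref{prop:normal}, we have shown that $1\in s\F[s]+s^{-1}\F[s^{-1}]$. This is false, so $\fA(\xi)\ne0$.

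By \eqref{eq:PD}, all the maps in Lemma~\ref{lem:criterion} a) are injective. It remains to count dimensions. By Proposition~\ref{prop:normal} and Lemma~\ref{lem:curve}, the groups $\Ext^i_{\cX_\F}(\cL,\cL)$ have dimensions $(1,0,0,1)$. By \ref{G4}, $\cZ$ and $\cZ_{j\pm1}$ meet like two coordinate axes in a smooth threefold, so the groups $\Ext^i_{\cX_\F}(\fA\sigma_\pm,\cL)$ have dimensions at most $(0,1,1,0)$. In both cases the groups vanish for $i>3$. For any other $\sigma'$ the supports are disjoint. Comparison with \eqref{eq:quiver} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:constant}
The isomorphism class of $\ker(\Mb_x\to Q_j)$ is the same for all $x\in C_j(\F)$, including the nodes.
\end{corollary}

\begin{proof}
The sheaves $\fA(\sigma^{(n)})$ and $\cL$ restrict to trivial bundles on the fibre over $x$, so $\Phi^0(\cL|_x)=\Mb_x^\vee$. Apply $\Phi^\bullet$ to $0\to\cL(-x)\to\cL\to\cL|_x\to0$. We obtain $\Mb_x^\vee/\sigma\cong\Phi^1(\cL(-x))$, and $\cL(-x)$ is independent of $x$.
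\end{proof}

\section{The end components}\label{sec:ends}

Let $\zeta$ be odd. Put $\sigma=\sigma_{1/2}$, $\cZ=\cZ_{1/2}$, $\cL=\fA\sigma$ and $x_0=C_{1/2}\cap C_{3/2}$. For $x\in C_{1/2}$, put $M'_x=\ker(\Mb_x\to Q_{1/2})$.

\subsection{The fibre at the node}

\begin{lemma}\label{lem:node}
We have $M'_{x_0}/\m M'_{x_0}\cong Q_{3/2}$, and $\m^nM'_{x_0}$ is free of rank $4$ over $\F[[T]]$ for $n\ge1$.
\end{lemma}

\begin{proof}
Write $M=\Mb_{x_0}$ and $M'=M'_{x_0}$. The cosocle of $M$ is $Q_{1/2}\oplus Q_{3/2}$. By Corollary~\ref{cor:constant}, $N=\ker(M\to Q_{3/2})$ is the module $N_z\oplus\varpi_DN_z$ of Proposition~\ref{prop:known} b). It is free of rank $4$ over $\F[[T]]$, and it contains $\m^nM'$ with finite index for $n\ge1$. This gives the second assertion.

Denote translation by $\varpi_D$ by a prime. Then $N/\m N$ has the basis $a,e,a',e'$, of distinct weights. In view of the cosocle of $M$, the elements $e,e'$ are among its minimal generators, while $a,a'\in\m M$. So we can choose $v\in M\setminus N$ of weight $-\frac32$ with $Zv\equiv a$ modulo $\m N$.

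Let $\mathrm{pr}:N\to N_z$ be the projection. For reasons of weight, $\mathrm{pr}(Zv)\in a+Z^3N_z$. By \eqref{eq:rel},
\[
(2ZYZ-YZ^2-Z^2Y)v\in\m^5M\subset\m^4N.
\]
Projecting, and using Proposition~\ref{prop:known} b), we get
\[
Z^2\,\mathrm{pr}(Yv)\equiv2ZYa-YZa\equiv(4-3)\,bZ^3e\pmod{Z^4N_z}.
\]
So $\mathrm{pr}(Yv)\equiv bZe$ modulo $Z^2N_z$. The other component of $Yv$ has weight $-\frac12$, so modulo $\m^2N$ it is a multiple of $e'$. This multiple is zero, because $Yv\in\m M$. Thus $Yv\equiv bZe$ modulo $\m^2N$.

Now $M'$ is spanned by $v,v',a,a'$ and $\m N$. Clearly $\m M'$ contains $Za$, $Ya'$ and $\m^2N$. As $b\ne0$, it also contains $Ze$ and $Ye'$. It therefore contains $\m N$, and then $a$ and $a'$. So $v,v'$ form a basis of $M'/\m M'$.
\end{proof}

\subsection{The main result}

Let $\cM$ be the inverse system of the sheaves $\fA(\sigma^{(n)})|_\cZ$. It carries an action of $H$, and its fibres are the $\Mb_x$. Let $\cM'$ be the kernel of the natural surjection $\cM\to Q_{1/2}\otimes\cL$. Its fibres are the $M'_x$. The coherent quotients $\cM/\m^n\cM'$ are cofinal in the system.

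\begin{proposition}\label{prop:graded}
For every $n\ge0$, the sheaf $\m^n\cM'/\m^{n+1}\cM'$ is a direct sum of copies of $\cL(x_0)$.
\end{proposition}

\begin{proof}
Let $n\ge1$. By Proposition~\ref{prop:end-fibre}, $M'_x/\m^nM'_x$ has dimension $4n-2$ for $x\ne x_0$. By Lemma~\ref{lem:node}, the dimension at $x_0$ is at most $4n-2$, so equality holds by semicontinuity. As $\cZ$ is reduced, $\cM'/\m^n\cM'$ is a vector bundle. Hence all $\gr^n\cM'$ are vector bundles, with fibres $\gr^nM'_x$.

Every fibre of $\gr^0\cM'$ is $Q_{3/2}$, so $\gr^0\cM'=Q_{3/2}\otimes\cL'$ for a line bundle $\cL'$. Multiplication by $Z$, from weight $-\frac12$ to weight $-\frac32$, is a map $\cL\to\cL'$. Its cokernel is the weight $-\frac32$ part of $\cM/\m\cM$, which is $\fA(\sigma_{3/2})|_\cZ$. By \ref{G4} this has length one and is supported at $x_0$. So $\cL'\cong\cL(x_0)$.

The surjection $\m/\m^2\otimes\gr^0\cM'\to\gr^1\cM'$ is bijective, as both sides have rank $4$. For $n\ge1$, the module $\m^nM'_x$ is free of rank $4$ over $\F[[T]]$ and needs $4$ generators over $\Lambda$. Hence $\m^{n+1}M'_x=T\m^nM'_x$, and $T:\gr^n\cM'\to\gr^{n+1}\cM'$ is an isomorphism.
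\end{proof}

\begin{theorem}\label{thm:end}
An end $\sigma$ satisfies the conditions of Lemma~\ref{lem:criterion}.
\end{theorem}

\begin{proof}
We first show that $\varinjlim_n\cExt^i_{\cX_\F}(\fA\sigma^{(n)},\cL)=0$ for $i>0$. This can be checked on completions. Put $\overline R=R/\varpi$, $S=R/I_{1/2}$ and $M=M_x/\varpi$, and choose a resolution $F_\bullet$ of $M$ by finite free $\overline R[[U]]$-modules. By the Artin--Rees property, the higher homology of $F_\bullet/\m^n$ is pro-zero. Since $M$ is flat over $\overline R$, the complex $F_\bullet\otimes S$ resolves $M\otimes S$, and the same remark applies to it. Therefore
\[
\varinjlim_n\Ext^i_{\overline R}(M/\m^nM,S)=H^i\Hom^{\rm cont}_{\overline R}(F_\bullet,S)=\varinjlim_n\Ext^i_S\bigl((M\otimes S)/\m^n,S\bigr).
\]
By Proposition~\ref{prop:graded}, the system $(M\otimes S)/\m^n$ is pro-isomorphic to a system of free $S$-modules. So the right side vanishes for $i>0$.

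It follows that
\[
\Phi^i(\cL)=\varinjlim_nH^i\bigl(\cZ,\mathcal{H}om(\cM/\m^n\cM',\cL)\bigr).
\]
The bundle on the right contains $\sigma\otimes\cO_\cZ$. By Proposition~\ref{prop:graded}, the quotient is a successive extension of copies of $\cO(-x_0)$, which has no cohomology by Lemma~\ref{lem:curve}. Hence $\Phi^0(\cL)=\sigma$, and $\Phi^i(\cL)=0$ for $i>0$.
\end{proof}

\section{The categorical correspondence}

\begin{theorem}\label{thm:final}
Let $\sigma,\sigma'\in\cC$. Suppose that $\zeta$ is odd, or that all constituents of $\sigma$ are generic. Then
\[
\Ext^i_\cC(\sigma',\sigma)\longrightarrow\Ext^i_\cX(\fA\sigma',\fA\sigma)
\]
is bijective for all $i$. Consequently Theorems~\ref{thm:main} and~\ref{thm:even} and Corollary~\ref{cor:main} hold.
\end{theorem}

\begin{proof}
By d\'evissage we may take $\sigma$ irreducible. The first assertion then follows from Theorems~\ref{thm:generic} and~\ref{thm:end} and Lemma~\ref{lem:criterion}. It gives property a) of Theorem~\ref{thm:main}. Properties b) and c) follow from Theorem~\ref{thm:construction}, because a point with values in a finite local ring lifts to a chart after an unramified extension. Since $\fA$ is bijective on $\Hom$ and $\Ext^1$, its essential image is closed under extensions, which gives Corollary~\ref{cor:main}.

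If $\zeta$ is even, the substacks $\cZ_j$ with $\sigma_j$ generic are closed in the full stack and miss the Steinberg fibres. Sheaves supported on them extend by zero, with the same extension groups. This gives Theorem~\ref{thm:even}.
\end{proof}

\begin{thebibliography}{DEG26}
\bibitem[CDN23]{CDN23} P.~Colmez, G.~Dospinescu, W.~Nizio\l, \emph{Factorisation de la cohomologie \'etale $p$-adique de la tour de Drinfeld}, Forum Math. Pi 11 (2023).
\bibitem[DEG22]{DEG22} A.~Dotto, M.~Emerton, T.~Gee, \emph{Localization of smooth $p$-power torsion representations of $\GL_2(\Qp)$}, arXiv:2207.04671.
\bibitem[DEG26]{DEG26} A.~Dotto, M.~Emerton, T.~Gee, \emph{A categorical $p$-adic Langlands correspondence for $\GL_2(\Qp)$}, arXiv:2603.26887.
\bibitem[DPS23]{DPS23} G.~Dospinescu, V.~Pa\v sk\=unas, B.~Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. reine angew. Math. 801 (2023).
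\bibitem[EG23]{EG23} M.~Emerton, T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, 2023.
\bibitem[EGH]{EGH} M.~Emerton, T.~Gee, E.~Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.
\bibitem[HM]{HM} D.~Hansen, L.~Mann, \emph{$p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet--Langlands correspondence}, arXiv:2207.04073.
\bibitem[HP04]{HP04} U.~Hartl, R.~Pink, \emph{Vector bundles with a Frobenius structure on the punctured unit disc}, Compos. Math. 140 (2004).
\bibitem[HW24a]{HW24a} Y.~Hu, H.~Wang, \emph{On some $p$-adic and mod $p$ representations of quaternion algebra over $\Qp$}, arXiv:2301.06053.
\bibitem[HW24b]{HW24b} Y.~Hu, H.~Wang, \emph{On some mod $p$ representations of quaternion algebra over $\Qp$}, arXiv:2201.01464.
\bibitem[JL]{JL} C.~Johansson, J.~Ludwig, \emph{A quotient of the Lubin--Tate tower II}, with an appendix by D.~Hansen, arXiv:1812.08203.
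\bibitem[JNWE]{JNWE} C.~Johansson, J.~Newton, C.~Wang-Erickson, \emph{Moduli stacks of Galois representations and the $p$-adic local Langlands correspondence for $\GL_2(\Qp)$}, arXiv:2403.19565.
\bibitem[Lud17]{Lud17} J.~Ludwig, \emph{A quotient of the Lubin--Tate tower}, Forum Math. Sigma 5 (2017).
\bibitem[LvO96]{LvO96} H.~Li, F.~van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.
\bibitem[LW25]{LW25} H.~Liu, H.~Wang, \emph{On the finite length of some $p$-adic representations of the quaternion algebra over $\Qp$}, arXiv:2510.19218.
\bibitem[Man22]{Man22} L.~Mann, \emph{A $p$-adic $6$-functor formalism in rigid-analytic geometry}, arXiv:2206.02022.
\bibitem[Pas13]{Pas13} V.~Pa\v sk\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES 118 (2013).
\bibitem[Pas15]{Pas15} V.~Pa\v sk\=unas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).
\bibitem[RZ96]{RZ96} M.~Rapoport, Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.
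\bibitem[Sav05]{Sav05} D.~Savitt, \emph{On a conjecture of Conrad, Diamond, and Taylor}, Duke Math. J. 128 (2005).
\bibitem[Sch13]{Sch13} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sch18]{Sch18} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[Str08]{Str08} M.~Strauch, \emph{Geometrically connected components of Lubin--Tate deformation spaces with level structures}, Pure Appl. Math. Q. 4 (2008).
\bibitem[Tan26]{Tan26} C.~Tang, \emph{On the self-extensions of the mod $p$ Jacquet--Langlands correspondence over $\Qp$}, arXiv:2611.24405.
\bibitem[Wei17]{Wei17} J.~Weinstein, \emph{$\operatorname{Gal}(\overline{\mathbb Q}_p/\Qp)$ as a geometric fundamental group}, Int. Math. Res. Not. (2017).
\bibitem[Zav]{Zav} B.~Zavyalov, \emph{Almost coherent modules and almost coherent sheaves}, arXiv:2110.15773.
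\end{thebibliography}

\end{document}
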